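\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\kk}{\mathbf k}
\newcommand{\oF}{\overline F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\x}{\times}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
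\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title[Twisted Hecke operators and lifting]{Twisted Hecke operators on $\PP^1$ and cyclic lifting over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L/F$ be a cyclic extension of non-archimedean local fields and let $D$ be a central division algebra over $F$. We twist the Hecke operators for $D^\x$-bundles on $\PP^1$ by the character of $F^\x$ attached to $L$. We prove that their eigenvalues on an irreducible representation of $D^\x$ are the normalized character values of its Langlands lifting to $L$, whenever this lifting is square-integrable. There is no restriction on the depth, the degrees or the characteristic. This is the local field counterpart of a formula of Braverman and Kazhdan for finite fields; without the twist it is false.

The proof, by integration over Jacobians of spectral curves, also gives a purely local construction of the lifting and a base change theorem for the spectra of Hecke operators on $\PP^1$ with any number of marked points.
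\end{abstract}
\maketitle

\section{Introduction and setup}

\subsection{}\label{setup}
Over a finite field, Braverman and Kazhdan \cite[Theorem 1.6]{BK1} expressed the character of the lifting of a cuspidal representation of $\GL(N)$ through eigenvalues of Hecke operators for bundles on $\PP^1$ trivialized at $0$ and $\infty$. They proposed to carry this over to a local field. There the lifting (base change) is known to exist by a comparison of global trace formulas \cite{AC,HL}, and a formula of this kind would describe it by an explicit local integral. In this paper we prove such a formula. The Hecke operators have to be twisted, in a way which cannot be seen over a finite field.

Let $F$ be a non-archimedean local field of any characteristic, with uniformizer $\varpi$. Let $L/F$ be a cyclic extension of degree $a>1$. We fix a generator $\sigma$ of its Galois group and a character $\kappa$ of $F^\x$ with kernel $\Nm(L^\x)$, where $\Nm$ is the norm.

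Let $D$ and $D'$ be central division algebras of the same degree $N$, over $F$ and over $L$ respectively. We regard $\kappa$ also as a character of $D^\x$, through the reduced norm $\Nrd$. Representations are smooth and complex. An irreducible representation $\pi$ of $D^\x$ is finite-dimensional, and $\chi_\pi$ denotes its character. We call $\pi$ {\em regular} if $\pi\otimes\kappa^j\not\simeq\pi$ for $0<j<a$. This is automatic when $a$ is prime to $N$.

The Jacquet--Langlands correspondence identifies $\pi$ with an essentially square-integrable representation of $\GL(N,F)$. Its lifting to $\GL(N,L)$ is essentially square-integrable exactly when $\pi$ is regular. In that case the lifting corresponds to an irreducible representation $\Lift(\pi)$ of $D'^\x$, and the two have the same character on regular elliptic classes up to the sign $(-1)^{N-1}$. Otherwise the lifting is parabolically induced and its character vanishes on these classes.

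\subsection{Bundles on $\PP^1$ and Hecke operators}
A {\em $D$-bundle} is a vector bundle of rank $N^2$ on $\PP^1$ with a right action of $D$. Every $D$-bundle is of the form $D\otimes\cO(k)$ (Lemma \ref{bundles}). So, up to twists by $\cO(\infty)$, the $D$-bundles trivialized at $0$ and $\infty$ are classified by $D^\x$. Left multiplication by a monic polynomial $u\in D[t]$ of degree $m$ is an embedding $D\otimes\cO(-m\infty)\to D\otimes\cO$. This is a Hecke modification along the divisor $\Nrd u=0$, and it acts on $D^\x$ through multiplication by $u(0)$.

For a separable monic $g\in F[t]$ of degree $mN$, let $Y_g$ be the $F$-scheme of monic $u\in D[t]$ of degree $m$ with $\Nrd u=g$.

\begin{lemma}\label{Y}
$Y_g$ is smooth and geometrically irreducible, and $Y_g(F)$ is compact. There is a nowhere vanishing top form $\omega$ on $Y_g$. It is unique up to a constant, and invariant under conjugation.
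\end{lemma}

Up to a constant, the usual Hecke operator is convolution with the image of the measure $|\omega|$ under $u\mapsto u(0)$. For Hecke operators over local fields in general see \cite{BK3,EFK}. The projective line with two marked points is studied in \cite{BK2} and, for a division algebra, in \cite{K2}. We use no results from these papers.

The same construction for $D'$ gives $L$-varieties $Y'_f$. A monic $f\in L[t]$ of degree $nN$ is {\em admissible} if $\Nm f\in F[t]$ is separable and $Y'_f(L)\ne\emptyset$. For such $f$ let $\mu'_f$ be the probability measure on $Y'_f(L)$ proportional to $|\omega|$. If $f(0)\neq0$, then $\int\Pi(u'(0))\,d\mu'_f(u')$ is a scalar $\eta'_f(\Pi)$ for every irreducible representation $\Pi$ of $D'^\x$.

\subsection{Twisted Hecke operators}\label{twist}
Let $f$ be admissible of degree $nN$. Put $m=an$ and $Y=Y_{\Nm f}$. For $u\in Y(F)$ the right $D$-module
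$$W_u=D[t]/uD[t]$$
has the basis $1,t,\dots,t^{m-1}$. It is also a module over $F[t]/(\Nm f)\simeq L[t]/(f)$, and hence over $D\otimes_FL$. Counting dimensions, we see that it is free of rank $n$ over this simple algebra.

Fix an $F$-basis $\ell_1,\dots,\ell_a$ of $L$, and choose a basis $w_1,\dots,w_n$ of $W_u$ over $D\otimes_FL$. Let $\Delta(u)\in F^\x$ be the reduced norm of the matrix which expresses the $D$-basis $(w_j\ell_i)$ in terms of the $t^j$. Another choice of the $w_j$ multiplies $\Delta(u)$ by a norm from $L$. So $\kappa(\Delta(u))$ is well defined.

\begin{lemma}\label{mass}
The measure $\kappa(\Delta)|\omega|$ on $Y(F)$ is invariant under conjugation, and its total mass is not zero.
\end{lemma}

Let $\mu_f$ be the multiple of this complex measure with total mass $1$. It is independent of $\omega$ and of the $\ell_i$. If $f(0)\ne0$ and $\pi$ is irreducible, then $\int\pi(u(0))\,d\mu_f(u)$ is a scalar $\eta_f(\pi)$. This is the eigenvalue of the {\em twisted Hecke operator}.

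One can think of $\Delta$ as the theta function of the modified bundle. The weight $\kappa(\Delta)$ is of the same type as Kazhdan's transfer factor \cite{K1}. Over a finite field every element is a norm, so there is nothing to twist by.

\subsection{The character of the lifting}
Our main result is the following.

\begin{theorem}\label{main}
Let $\pi$ be a regular irreducible representation of $D^\x$, and let $\Pi=\Lift(\pi)$.
\begin{enumerate}
\item $\eta_f(\pi)=\eta'_f(\Pi)$ for every admissible $f$ with $f(0)\ne0$.
\item Let $x\in D'^\x$ and $f=\Nrd(t+x)$. If $\Nm f$ is separable, then
\begin{equation}\label{formula}
\int_{Y(F)}\pi(u(0))\,d\mu_f(u)=\frac{\chi_\Pi(x)}{\dim\Pi}\cdot\operatorname{Id}.
\end{equation}
\end{enumerate}
\end{theorem}

The elements $x$ in (ii) are dense, and $\dim\Pi$ is recovered from the right side of \eqref{formula} by the orthogonality relations. So \eqref{formula} determines the whole character of $\Pi$. The twist cannot be omitted; see Subsection \ref{counter}.

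\subsection{A local construction of the lifting}\label{local}
Choose a central division algebra $\DD$ of degree $aN$ over $F$ which contains $L$ and in which the centralizer of $L$ is $D'$. (Lift the invariant of $D'$ from $(\ZZ/N)^\x$ to $(\ZZ/aN)^\x$.) Put
$$\Sigma=\{\delta\in\DD\mid \delta\ell=\sigma(\ell)\delta\ \text{ for all }\ell\in L\},\qquad \Sigma^\x=\Sigma\setminus\{0\}.$$
If $\delta\in\Sigma^\x$, then $\delta^a\in D'$. Its reduced characteristic polynomial has coefficients in $F$, because conjugation by $\delta$ fixes $\delta^a$ and induces $\sigma$ on $L$.

For a field $K\supset F$ and $z\in K^\x$, let $[z]\in\Br K$ be the class of the cyclic algebra $(L\otimes_FK,\sigma,z)$. The map $z\mapsto[z]$ identifies $F^\x/\Nm(L^\x)$ with the $a$-torsion of $\Br F$. The class $N[\DD]$ has order $a$. Hence
$$D^\x_*=\{\gamma\in D^\x\mid[\Nrd\gamma]=N[\DD]\}$$
is a coset of $\ker\kappa$ which generates $D^\x/\ker\kappa$.

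An irreducible representation $\Pi$ of $D'^\x$ is {\em $\sigma$-invariant} if it admits an {\em extension} $\widetilde\Pi:\Sigma^\x\to\GL(\Pi)$, that is, a map with $\widetilde\Pi(s\delta s')=\Pi(s)\widetilde\Pi(\delta)\Pi(s')$ for $s,s'\in D'^\x$. An extension is unique up to a scalar.

\begin{theorem}\label{shintani}
\begin{enumerate}
\item There is a bijection $\Norm$ from the $D'^\x$-conjugacy classes in $\Sigma^\x$ to the conjugacy classes in $D^\x_*$ such that $\Norm\delta$ and $\delta^a$ have the same reduced characteristic polynomial.
\item For every regular $\pi$ there are a unique $\sigma$-invariant $\Pi$ and a unique extension $\widetilde\Pi$ with
$$\Tr\widetilde\Pi(\delta)=\chi_\pi(\Norm\delta)\qquad(\delta\in\Sigma^\x).$$
The map $\pi\mapsto\Pi$ is a bijection from the regular representations, modulo twisting by $\kappa$, to the $\sigma$-invariant ones.
\item $\eta_f(\pi)=\eta'_f(\Pi)$ for every admissible $f$ with $f(0)\neq0$.
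\item $\Pi=\Lift(\pi)$.
\end{enumerate}
\end{theorem}

The proof of (i)--(iii) is purely local. It uses neither the existence of the lifting nor the classification of representations. A global argument appears only in (iv), where our construction is compared with the known one.

\subsection{More marked points}
Let $t_1,\dots,t_r\in F$ be distinct. Let $\pi_1,\dots,\pi_r,\pi_\infty$ be regular, and let $\Pi_j,\widetilde\Pi_j$ be as in Theorem \ref{shintani}. Put
$$V=(\pi_1\otimes\dots\otimes\pi_r\otimes\pi_\infty)^{\ker\kappa},\qquad V'=(\Pi_1\otimes\dots\otimes\Pi_r\otimes\Pi_\infty)^{D'^\x}.$$
These are multiplicity spaces for bundles trivialized at $t_1,\dots,t_r,\infty$. Over the real numbers the analogous spaces carry the Gaudin model \cite{EFK}. For admissible $f$ which does not vanish at the $t_j$, we have the operator
$$h_f=\int\pi_1(u(t_1))\otimes\dots\otimes\pi_r(u(t_r))\otimes1\ d\mu_f(u)$$
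on $V$, and the operator $h'_f$ on $V'$ defined in the same way by $\mu'_f$. All $\gamma\in D^\x_*$ act on $V$ by the same operator $\tau$. All $\delta\in\Sigma^\x$ act on $V'$, through the $\widetilde\Pi_j$, by the same operator $\tau'$.

\begin{theorem}\label{gaudin}
\begin{enumerate}
\item The pairs $(h_f,h'_f)$ span a commutative subalgebra $\mathcal H$ of $\End V\x\End V'$.
\item For every idempotent $e\in\mathcal H$ we have $\Tr(e\tau,V)=\Tr(e\tau',V')$.
\item If $a$ is prime to $N$, then every joint eigenvalue of the $h_f$ on $V$ is a joint eigenvalue of the $h'_f$ on $V'$.
\end{enumerate}
\end{theorem}

We do not treat the Hecke operators of the split group, curves of higher genus, or non-Galois extensions.

\subsection{Spectral curves and sketch of the proof}\label{sketch}
Fix an admissible $f$ of degree $nN>0$. Let $B$ be the $F$-variety of polynomials
$$b(t,y)=y^N+b_1(t)y^{N-1}+\dots+b_N(t)$$
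such that $\deg b_j\le jm$ and $b_N$ is a non-zero constant multiple of $\Nm f$. Let $\cP$ and $\cQ$ be the $F$-varieties with
$$\cP(F)=Y(F)\x D^\x,\qquad\cQ(F)=Y'_f(L)\x\Sigma^\x,$$
the second being defined by restriction of scalars. We write their points as polynomials $P=u\gamma\in D[t]$ and $Q=u'\delta\in\Sigma[t]$. Both varieties map to $B$:
$$b(P)=\Nrd(y-P),\qquad b(Q)=\Nrd_{D'}(y-Q^a).$$
Multiplication of $\gamma$ by $\varpi^a$ and of $\delta$ by $\varpi$ induce the same scaling of $B(F)$. Let $d\gamma$ and $d\delta$ be the invariant probability measures on the compact spaces $D^\x_*/\varpi^{a\ZZ}$ and $\Sigma^\x/\varpi^\ZZ$. All our results come from the following identity.

\begin{theorem}\label{geometric}
The measures $\mu_f\x d\gamma$ and $\mu'_f\x d\delta$ have the same direct image in the quotient of $B(F)$ by this scaling.
\end{theorem}

The argument has three steps.

{\em Step 1.} A general $b$ defines a smooth curve $C$. Modulo conjugation, the fibers $\cP_b$ and $\cQ_b$ are open subsets of two torsors over the Jacobian of $C$. They carry the same invariant volume form, but they need not have rational points at the same time.

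{\em Step 2.} The function $y$ defines a class $[y]\in\Br C$, which measures the obstruction to rational points on $\cQ_b$. On the other hand, the restriction of $\kappa(\Delta)$ to $\cP_b(F)$ is the character of $\Pic^0C$ given by pairing with the same class. By duality, the integral of $\kappa(\Delta)$ is non-zero exactly when $\cQ_b(F)\neq\emptyset$. This gives Theorem \ref{geometric}.

{\em Step 3.} By restricting $b$ to $t=0$ and $t=\infty$, we identify class functions on $D^\x_*$ and on $\Sigma^\x$, compatibly with Hecke operators. The operators $h'_f$ have simple joint spectrum on these functions, so the two bases of characters must match.

The description of polynomial matrices by line bundles in Step 1 is that of Beauville \cite{Be}. The idea in Step 2 of integrating a Brauer class along the fibers of a Hitchin map, and reading it as a character by Tate duality, is due to Groechenig, Wyss and Ziegler \cite{GWZ}. They used it to prove topological mirror symmetry.

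\section{Hecke modifications and proof of Lemma \ref{Y}}

\subsection{Bundles}
The next lemma holds for any central division algebra over $F$, and we shall also apply it to $\DD$.

\begin{lemma}\label{bundles}
Every $D$-bundle is isomorphic to some $D\otimes\cO(k)$.
\end{lemma}
\begin{proof}
The generic fiber is one-dimensional over the division algebra $D\otimes F(t)$. The Harder--Narasimhan filtration is stable under $D$, so it is trivial. Hence the bundle is $M\otimes\cO(k)$ for a $D$-module $M$ of dimension one.
\end{proof}

\subsection{The variety $Y_g$}
Over the algebraic closure $\oF$ we identify $D$ with the matrix algebra. Suppose that $\det u=g$. At each root $x$ of $g$ the matrix $u(x)$ has corank one; let $e_x$ be a non-zero row vector with $e_xu(x)=0$. The map $w\mapsto(e_xw(x))_x$ identifies $\oF[t]^N/u\oF[t]^N$ with $\oF^{mN}$. This quotient is also identified with the vector polynomials of degree less than $m$. Therefore the determinant $\vartheta(e)$ of the square matrix with rows $(e_x,xe_x,\dots,x^{m-1}e_x)$ is not zero.

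Conversely, if $\vartheta(e)\ne0$, the linear equations $e_xu(x)=0$ have a unique monic solution of degree $m$, and its determinant is $g$. Both constructions work over any $\oF$-algebra. Thus
\begin{equation}\label{lines}
(Y_g)_{\oF}\simeq(\PP^{N-1})^{mN}\setminus\{\vartheta=0\}.
\end{equation}

\begin{lemma}\label{product}
\begin{enumerate}
\item Over $\oF$, every invertible function on a product of varieties $Y_g$ is constant.
\item If $gg_1$ is separable, then the multiplication map $Y_g\x Y_{g_1}\to Y_{gg_1}$ is an open embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The polynomial $\vartheta$ is linear in each $e_x$. So its irreducible factors involve disjoint sets of the $e_x$, and no non-trivial Laurent monomial in these factors has multidegree zero. The same applies to a product.

(ii) At the roots of $g$, the vectors $e_x$ for $uu_1$ are those for $u$. Consider the open subset of $Y_{gg_1}$ where these vectors satisfy $\vartheta\ne0$. There they determine $u$, and $u$ divides the given polynomial on the left. This defines the inverse map.
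\end{proof}

\begin{proof}[Proof of Lemma \ref{Y}]
By \eqref{lines}, the scheme $Y_g$ is smooth and geometrically irreducible of dimension $mN^2-mN$. It is defined by $mN$ equations in an affine space of dimension $mN^2$, so these equations are transversal. The Gelfand--Leray form $du/d(\Nrd u)$ is therefore nowhere zero. It is unique by Lemma \ref{product}(i). It is invariant under conjugation because $\PGL(N)$ has no non-trivial characters.

The Gauss norm on $D[t]$ is multiplicative, and $g=uu^\sharp$ with $u^\sharp\in D[t]$ monic. Hence $\|u\|\le\|g\|$, and $Y_g(F)$ is compact.
\end{proof}

\subsection{Properties of $\Delta$}\label{delta}
Let $s\in D^\x$. Left multiplication by $s$ is an isomorphism $W_u\to W_{sus^{-1}}$ which sends $t^j$ to $t^js$. So conjugation changes $\Delta$ by $\Nrd(s)^{\pm m}$, which is an $a$-th power. This proves the first assertion of Lemma \ref{mass}. The second will be proved in Subsection \ref{end}.

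If we represent the $w_j$ by fixed polynomials, then $\Delta$ becomes a regular function on $Y$, invertible near a given point. In particular $\kappa(\Delta)$ is locally constant on $Y(F)$.

Finally, let $f,f_1$ be admissible, with $\Nm(ff_1)$ separable. There is an exact sequence
$$0\to W_{u_1}\overset{u}{\longrightarrow}W_{uu_1}\to W_u\to0,$$
compatible with the actions of $D$ and $L$. The basis $1,\dots,t^{m-1},u,ut,\dots$ of the middle term differs from the monomial basis by a unipotent matrix. Hence
\begin{equation}\label{deltamult}
\kappa(\Delta(uu_1))=\text{const}\cdot\kappa(\Delta(u))\,\kappa(\Delta(u_1)).
\end{equation}

\section{Spectral curves and their Jacobians}
In this section and the next one we keep the notation of Subsection \ref{sketch}.

\subsection{The curves}
A point $b\in B$ defines a curve $C$ in the total space of $\cO(m)$. The projection $p:C\to\PP^1$ has degree $N$, and $p_*\cO_C=\bigoplus_{j=0}^{N-1}\cO(-jm)$. So $C$ is geometrically connected. Let $B^\circ\subset B$ be the open subset where $C$ is smooth, and let $\cP^\circ,\cQ^\circ$ be its preimages.

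\begin{lemma}
$B^\circ$ is not empty.
\end{lemma}
\begin{proof}
We may assume that $N\geq2$. The curve is smooth along $y=0$, since $\Nm f$ is separable. At a point with $y\neq0$, in either standard chart, it is singular when $b/y$ and its two partial derivatives vanish. By varying $b_{N-1}$ we can prescribe the value of $b/y$ and its $t$-derivative, without changing its $y$-derivative. If $\Nm f$ is non-zero at the point, we can also vary the $y$-derivative by scaling $b_N$.

Thus a singularity at a given point imposes three conditions on $b$, except along finitely many fibers of $p$, where it imposes at least two. The lemma follows by counting dimensions.
\end{proof}

Let $b\in B^\circ$. Put $H=p^*(\infty)$, and let $Z\subset C$ be the divisor $y=0$. It is the spectrum of $F[t]/(\Nm f)$. Over $L$ it is the disjoint union of the conjugates of $Z_1=\{y=f(t)=0\}$. The rational function $y$ has divisor
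\begin{equation}\label{divy}
Z-mH=\Nm(Z_1-nH).
\end{equation}

\subsection{The Brauer class}
For a smooth projective geometrically connected curve $C$ over a field $K$, evaluation at closed points followed by corestriction gives a pairing
$$\langle\ ,\ \rangle:\Br C\x\Pic C\to\Br K.$$
For $\alpha\in\Br K$ we have $\langle\alpha,A\rangle=\deg(A)\,\alpha$. We need the following part of the duality theorem of Lichtenbaum \cite{Li}; in positive characteristic it is due to Saito \cite[\S9]{Sa}.

\begin{theorem}\label{duality}
If $K$ is a non-archimedean local field, then a class in $\Br C$ which pairs trivially with $\Pic C$ is zero.
\end{theorem}

Return to our curve $C$, with $b\in B^\circ(K)$ for some field $K\supset F$. By \eqref{divy}, the function $y$ is locally the product of a unit and a norm. So $[y]$ lies in $\Br C\subset\Br K(C)$. Note also that $[y]=[y/t^m]$. By the projection formula,
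\begin{equation}\label{pairing}
\langle[y],A\rangle=[\det(y,\cO_A)],\qquad\langle[y],H\rangle=[\Nrd\gamma].
\end{equation}
Here $A$ is any effective divisor disjoint from $Z$ and $H$, and $\gamma$ is the leading coefficient of any $P\in\cP_b(K)$.

\subsection{Rational points of the fibers}
By $\Pic^0C$ we mean the group of line bundles of degree zero on $C$. It is a subgroup of $J(F)$, where $J$ is the Jacobian.

\begin{proposition}\label{points}
Let $b\in B^\circ(F)$.
\begin{enumerate}
\item $\cP_b(F)\ne\emptyset$ if and only if $[D]=0$ in $\Br C$. In this case $\Pic C=\Pic^0C\oplus\ZZ H$, and the $D^\x$-conjugacy classes in $\cP_b(F)$ form a torsor over $\Pic^0C$.
\item $\cQ_b(F)\ne\emptyset$ if and only if $[y]=[\DD]$ in $\Br C$. In this case the $D'^\x$-conjugacy classes in $\cQ_b(F)$ form a torsor over $\Pic^0C$.
\end{enumerate}
The ``only if'' part of {\rm(ii)} holds over any field $K\supset F$.
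\end{proposition}
\begin{proof}
(i) Let $y$ act on $D\otimes\cO_{\PP^1}$ by left multiplication by $P$. We get a vector bundle $\cM_P$ of rank $N$ on $C$ with a right action of $D$. Conjugacy classes in $\cP_b(F)$ correspond in this way to isomorphism classes of such bundles $\cM$ with $p_*\cM\simeq D\otimes\cO$.

A bundle $\cM$ of rank $N$ with an action of $D$ exists exactly when $D$ splits over $F(C)$: take a $D$-stable lattice in the simple module. By Lemma \ref{bundles}, a twist of $\cM$ by a multiple of $H$ has trivial direct image. Any other such bundle is $\cM\otimes\xi$ for a unique $\xi\in\Pic C$. If $p_*\cM=D\otimes\cO$ and $p_*(\cM\otimes\xi)=D\otimes\cO(k)$, then the Euler characteristics show that $\deg\xi=kN$. This proves (i).

(ii) Let $L$, $Q$ and $y=Q^a$ act on $\DD\otimes\cO_{\PP^1}$ by left multiplication. We get a vector bundle $\cN_Q$ of rank $aN$ on $C_L$ with a right action of $\DD$. It comes with a map
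$$Q:\cN_Q\to\cN_Q(nH)$$
which commutes with $\cO_C$ and $\DD$, is $\sigma$-semilinear over $L$, and satisfies $Q^a=y$. Its image is stable under $L$ and $\DD$. So it equals $\cN_Q(nH-Z')$ for a divisor $Z'$ on $C_L$ with $\Nm Z'=Z$. The cokernel is killed by $f(t)$, hence $Z'=Z_1$.

Conversely, suppose that we are given a bundle $\cN$ with all this structure and with $Z'=Z_1$. By Lemma \ref{bundles}, after a twist by a multiple of $H$ its direct image on $\PP^1$ is $\DD\otimes\cO$. By the Skolem--Noether theorem we may assume that $L$ acts on it in the standard way. So $\cN$ comes from a point of $\cQ_b(F)$, unique up to conjugation by $D'^\x$.

The generic fiber of $\cN$ has dimension $a^2N$ over $F(C)$. It is a left module over the cyclic algebra with class $[y]$, which has degree $a$, and a right module over $\DD$, which has degree $aN$. Such a bimodule exists exactly when $[y]=[\DD]$. This proves the ``only if'' part, over any field.

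Given such a bimodule, choose a lattice $\cN$ in it stable under $L$ and $\DD$. Then $Q\cN=\cN(nH-Z')$ for some divisor $Z'$ with $\Nm Z'=Z$. The divisors on $C_L$ form a permutation module for the Galois group, so the divisor $Z'-Z_1$ of norm zero is of the form $\sigma A-A$. Replacing $\cN$ by $\cN(A)$, we achieve $Z'=Z_1$. Thus $\cQ_b(F)\neq\emptyset$.

Finally, take two points $Q,Q'$. The homomorphisms $\cN_Q\to\cN_{Q'}$ which commute with $L$ and $\DD$ form a line bundle on $C_L$. The rule $\phi\mapsto Q'\phi Q^{-1}$ is a descent datum on it. Hence $\cN_{Q'}\simeq\cN_Q\otimes\xi$ for a unique $\xi\in\Pic C$, and $\deg\xi=0$. Conversely, every $\xi\in\Pic^0C$ occurs, by Lemma \ref{bundles} again.
\end{proof}

\subsection{Volumes of the fibers}
Let $\Omega$ and $\Omega'$ be top forms on $\cP$ and $\cQ$, defined over $F$, which are products of the forms $\omega$ with invariant forms on the second factors. Fix a nowhere vanishing top form $db$ on $B$. The proof below shows that $\cP^\circ$ and $\cQ^\circ$ are smooth over $B^\circ$. So we have the forms $\Omega_b=\Omega/db$ and $\Omega'_b=\Omega'/db$ on the fibers.

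\begin{proposition}\label{volumes}
There is a constant $c>0$ with the following properties, for all $b\in B^\circ(F)$.
\begin{enumerate}
\item The image of $|\Omega_b|$ on the set of conjugacy classes in $\cP_b(F)$ is invariant under $\Pic^0C$.
\item If $\cP_b(F)$ and $\cQ_b(F)$ are both non-empty, then $\vol\cP_b(F)=c\cdot\vol\cQ_b(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first work over $\oF$. Letting $y$ act on $\cO_{\PP^1}^N$ by $P$ gives a line bundle $\cL_P$ on $C$, of degree $d=mN(N-1)/2$. A line bundle $\cL$ of this degree has trivial direct image exactly when $\cL(-H)$ has no cohomology. So $P\mapsto\cL_P$ makes $\cP^\circ$ a $\PGL(N)$-torsor over the complement of the theta divisor $\Theta$ in the relative Picard scheme of degree $d$ (cf.\ \cite{Be}). In particular $\cP^\circ\to B^\circ$ is smooth with irreducible fibers.

The form $\Omega_b$ is invariant under $\PGL(N)$. Hence it is the product of a fixed invariant form on this group and a nowhere vanishing form $\nu_b$ on the complement of $\Theta$. The divisor $\Theta$ is irreducible (or empty, in genus zero), so this complement has only constant invertible functions. Therefore $\nu_b$ is translation invariant, and we may regard it as a form on $J$.

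Next write $\DD\otimes\oF=\End(V_1\oplus\dots\oplus V_a)$. Here the $V_i=\oF^N$ are the eigenspaces of $L$, numbered so that $\Sigma$ maps $V_{i+1}$ to $V_i$. A point of $\cQ$ is a tuple $(Q_1,\dots,Q_a)$ of matrix polynomials of degree $n$, where $\det Q_i$ is a non-zero multiple of the corresponding conjugate $f_i$ of $f$. The map
$$\pr:\cQ\to\cP,\qquad Q\mapsto Q_1\cdots Q_a,$$
commutes with the maps to $B$.

The group $\prod_{i\ne1}\GL(V_i)$ acts on the fibers of $\pr$ by conjugation. Each orbit contains exactly one tuple with $Q_1,\dots,Q_{a-1}$ monic. By Lemma \ref{product}(ii), $\pr$ is therefore a torsor under this group over an open subset of $\cP$. Let $ds$ be an invariant form on the group. The ratio of $\Omega'$ and $\pr^*\Omega\wedge ds$ is invariant under the group and under right multiplication of $Q_a$ by constant matrices. So it is an invertible function on $\prod_iY_{f_i}$, and it is constant by Lemma \ref{product}(i).

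It follows that $Q\mapsto\cL_{\pr Q}$ makes $\cQ_b$ a torsor over an open subset of the Picard variety, under the group $(\prod_i\GL(V_i))/\mathbb G_m$. It also follows that $\Omega'_b$ is the product of the same form $\nu_b$ with an invariant form on this group which does not depend on $b$.

We now return to $F$. Choose base points $P\in\cP_b(F)$ and $Q\in\cQ_b(F)$, when they exist. The constructions in the proof of Proposition \ref{points} work in families, and give $F$-morphisms $\cP_b\to J$ and $\cQ_b\to J$. Over $\oF$ these are
$$P'\mapsto\cL_{P'}\otimes\cL_P^{-1},\qquad Q'\mapsto\cL_{\pr Q'}\otimes\cL_{\pr Q}^{-1}.$$
By Proposition \ref{points}, on $F$-points both have image $\Pic^0C$, and their fibers are free orbits of the compact groups $D^\x/F^\x$ and $D'^\x/F^\x$. So the direct images of $|\Omega_b|$ and $|\Omega'_b|$ are both multiples of the Haar measure $|\nu_b|$ on the compact open subgroup $\Pic^0C\subset J(F)$. The two factors do not depend on $b$.
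\end{proof}

\section{The determinant $\Delta$ and proof of Theorem \ref{geometric}}
For $P=u\gamma$ we write $\Delta(P)=\Delta(u)$. The class $[\Delta(P)]\in\Br K$ is defined for $P\in\cP(K)$, where $K$ is any field in which $F$ is algebraically closed.

\subsection{The split case}
The divisor used in the next proof is familiar from Sklyanin's separation of variables \cite{Sk}.

\begin{lemma}\label{split}
There are $\alpha_0\in\Br F$ and $k\in\ZZ$ such that, for every such field $K$ which splits $D$ and every $P\in\cP^\circ(K)$,
$$[\Delta(P)]=\alpha_0+k\langle[y],H\rangle+\langle[y],\cL_P\rangle.$$
\end{lemma}
\begin{proof}
We begin with a polynomial identity. Let $U$ be the $F$-variety of pairs $(P,v)$, where $P$ is any $N\x N$ matrix polynomial of degree $m$ with invertible leading coefficient $\gamma$, and $v$ is a column vector with
$$\beta:=\det(v,\gamma v,\dots,\gamma^{N-1}v)\ne0.$$
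Let $S$ be its coordinate ring. Put $R=S[t,y]/\det(y-P)$, and let $M=S[t]^N$, with $y$ acting by $P$.

The map $R\to M$, $r\mapsto rv$, has matrix $(v,Pv,\dots,P^{N-1}v)$ over $S[t]$. Its determinant has leading coefficient $\beta$. So $T=M/Rv$ is a finite projective $S$-module. The $S$-modules $R/yR$ and $M/yM$ are free of rank $mN$, with their monomial bases. Let $\Delta_v$ be the determinant of the map $R/yR\to M/yM$.

This map and the map $y:T\to T$ have the same cokernel, namely $M/(yM+Rv)$. So $\Delta_v$ and $\det(y,T)$ generate the same Fitting ideal, and they differ by a unit of $S$. The variety $U$ is a vector bundle over the variety of pairs $(\gamma,v)$, so this unit depends only on $(\gamma,v)$.

The substitution $(P,v)\mapsto(sPs^{-1},sv)$ multiplies $\Delta_v$ by $(\det s)^m$ and $\beta$ by $\det s$, and it preserves $\det(y,T)$. Hence the unit is $\beta^m$ times an invertible function of the characteristic polynomial of $\gamma$. We obtain
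\begin{equation}\label{fitting}
\Delta_v=c_0\,\beta^m(\det\gamma)^k\det(y,T),\qquad c_0\in F^\x,\ k\in\ZZ.
\end{equation}

Now let $P\in\cP^\circ(K)$. A general $v\in K^N$ is a section of $\cL_P$ whose divisor $A$ is disjoint from $H$ and $Z$. Then $\beta\neq0$, $T=\cL_P|_A$, and $v$ generates $W=K[t]^N/PK[t]^N$ over $K[t]$.

The module $W$ corresponds to $W_u$ under Morita equivalence, and $v,tv,\dots,t^{nN-1}v$ is a basis of $W$ over $L\otimes K$. If we compute $\Delta(P)$ with this basis, we get $\Delta_v$ times an element of $F^\x$ independent of $P$. Indeed, this element is the determinant which compares the bases $(t^j\ell_i)$ and $(t^j)$ of $F[t]/(\Nm f)$. Since $[\beta^m]=0$, the lemma follows from \eqref{fitting} and \eqref{pairing}.
\end{proof}

\subsection{Descent to $F$}
Let $X$ be a smooth geometrically irreducible $F$-variety, and let $\alpha\in\Br F(X)$. Assume that near each $F$-point we have $\alpha=[z]$ for an invertible function $z$. Let $K$ be the function field of the product of $X$ with the Severi--Brauer variety of $D$.

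\begin{lemma}\label{amitsur}
If the image of $\alpha$ in $\Br K$ comes from $\Br F$, then $\alpha$ takes the same value at all points of $X(F)$.
\end{lemma}
\begin{proof}
By Amitsur's theorem \cite{Am}, the kernel of $\Br F(X)\to\Br K$ is generated by $[D]$. So $\alpha$ itself comes from $\Br F$. It remains to recall that the Brauer group of a regular local ring embeds into that of its field of fractions.
\end{proof}

By Subsection \ref{delta}, the class $[\Delta]$ is locally of the required form.

\begin{proposition}\label{character}
\begin{enumerate}
\item Let $b\in B^\circ(F)$ and $P,P'\in\cP_b(F)$. If $\cM_{P'}\simeq\cM_P\otimes\xi$, then
$$[\Delta(P')]-[\Delta(P)]=\langle[y],\xi\rangle.$$
\item $\kappa(\Delta)$ takes a single value $\epsilon$ on the set of all $P\in\cP^\circ(F)$ with $\cQ_{b(P)}(F)\ne\emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Write $\xi=\cO(A_1-A_2)$, where $A_1,A_2$ are effective divisors of the same degree on $C\setminus(Z\cup H)$. Let $X$ be the variety of triples $(P'',A_1',A_2')$, where $A_1',A_2'$ are divisors of this kind and this degree, and $P''\in\cP_b$ maps to the point $A_1'-A_2'$ of $J$. (We use the morphism $\cP_b\to J$ with base point $P$.) Then $X$ is a torsor under a form of $\PGL(N)$ over an open subset of a product of two symmetric powers. So it is smooth and geometrically irreducible. Consider the class
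$$\alpha=[\Delta(P'')]-[\Delta(P)]-[\det(y,\cO_{A'_1})]+[\det(y,\cO_{A'_2})].$$
Its image in $\Br K$ is zero by Lemma \ref{split} and \eqref{pairing}. By Lemma \ref{amitsur}, its value at $(P',A_1,A_2)$ equals its value at $(P,A_2,A_2)$, which is zero.

(ii) Take $X=\cP^\circ\x_{B^\circ}\cQ^\circ$ and $\alpha=[\Delta(P)]$. This variety is smooth and geometrically irreducible, because $\cQ^\circ$ is, and $X\to\cQ^\circ$ is smooth with geometrically irreducible fibers. Over $K$ we have a tautological point of $\cQ_b$. So $[y]=[\DD]$ on the curve over $K$, by Proposition \ref{points}. Lemma \ref{split} now gives $\alpha=\alpha_0+(kN+d)[\DD]$ in $\Br K$, and Lemma \ref{amitsur} applies.
\end{proof}

\subsection{End of the proofs of Lemma \ref{mass} and Theorem \ref{geometric}}\label{end}
For $b\in B^\circ(F)$, let $I(b)$ be the integral of $\kappa(\Delta)|\Omega_b|$ over the set of $u\gamma\in\cP_b(F)$ with $\gamma\in D^\x_*$. We claim that
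\begin{equation}\label{fiber}
I(b)=c\,\epsilon\cdot\vol\cQ_b(F).
\end{equation}

Suppose first that $\cQ_b(F)\ne\emptyset$. Then $[y]=[\DD]$ in $\Br C$, so $a[\DD]=0$ there. In $\Br F$ the class $[D]$ is a multiple of $a[\DD]$, since both have order $N$. Hence $[D]=0$ in $\Br C$, and $\cP_b(F)\ne\emptyset$. By \eqref{pairing}, the leading coefficient of each point of $\cP_b(F)$ satisfies $[\Nrd\gamma]=\langle[\DD],H\rangle=N[\DD]$, so it lies in $D^\x_*$. Now \eqref{fiber} follows from Propositions \ref{volumes}(ii) and \ref{character}(ii).

It remains to show that $I(b)\ne0$ implies $\cQ_b(F)\neq\emptyset$. If $I(b)\neq0$, then $\cP_b(F)$ contains a point with $\gamma\in D^\x_*$. By \eqref{pairing}, this means that $[y]-[\DD]$ pairs trivially with $H$, and that all points of $\cP_b(F)$ have $\gamma\in D^\x_*$.

By Propositions \ref{volumes}(i) and \ref{character}(i), $I(b)$ is a multiple of the integral over $\Pic^0C$ of a character. This character is the composition of $\langle[y],\cdot\rangle$ with a faithful character of the $a$-torsion of $\Br F$. It must be trivial. So $[y]-[\DD]$ also pairs trivially with $\Pic^0C$.

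Since $\Pic C=\Pic^0C\oplus\ZZ H$, Theorem \ref{duality} gives $[y]=[\DD]$. Hence $\cQ_b(F)\ne\emptyset$, and \eqref{fiber} is proved.

The complements of $\cP^\circ$ and $\cQ^\circ$ are proper closed subvarieties, so they have measure zero. Integrate \eqref{fiber} against bounded functions on a fundamental domain for the scaling. We find that the direct image of $\kappa(\Delta)|\omega|\x d\gamma$ is a non-zero multiple of that of $\mu'_f\x d\delta$. Comparing total masses, we obtain both Lemma \ref{mass} (which is trivial for $f=1$) and Theorem \ref{geometric}. \qed

\section{Proof of Theorems \ref{shintani}, \ref{gaudin} and \ref{main}}

\subsection{Proof of Theorem \ref{shintani}(i)}\label{classes}
Let $\mathfrak c$ be the space of monic polynomials of degree $N$ over $F$ with non-zero constant term, modulo multiplication of the roots by $\varpi^a$. The reduced characteristic polynomials of $\gamma$ and of $\delta^a$ define continuous maps
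$$D^\x_*/\varpi^{a\ZZ}\longrightarrow\mathfrak c\longleftarrow\Sigma^\x/\varpi^\ZZ.$$

Both maps are injective on conjugacy classes. For the first this is the Skolem--Noether theorem. For the second, the minimal polynomial of $\delta^a$ over $L$ is determined by the characteristic polynomial, and has coefficients in $F$. It determines the subalgebra generated by $L$ and $\delta$, which is a cyclic algebra over $F(\delta^a)$. By the Skolem--Noether theorem in $\DD$, two elements with the same polynomial are conjugate by an element which centralizes $L$.

Admissible polynomials of degree $N$ exist: $\Nrd(t+x)$ is admissible for $x$ in a dense open subset of $D'$. Apply Theorem \ref{geometric} to one of them, and restrict $b$ to the fiber over $t=\infty$. We see that $d\gamma$ and $d\delta$ have the same image $\nu$ in $\mathfrak c$. The images of our two compact spaces are then both equal to the support of $\nu$. This proves (i), and shows that $\Norm$ preserves measures. \qed

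\subsection{Proof of Theorem \ref{shintani}(ii) and (iii)}
All the assertions are compatible with twisting $\pi$ by $\chi\circ\Nrd$ and $\Pi$ by $\chi\circ\Nm\circ\Nrd$, for an unramified character $\chi$ of $F^\x$. So we may restrict ourselves to representations $\pi$ trivial on $\varpi^a$ and representations $\Pi$ trivial on $\varpi$.

By Subsection \ref{classes}, $L^2(\mathfrak c,\nu)$ is the space of square-integrable class functions both on $D^\x_*/\varpi^{a\ZZ}$ and on $\Sigma^\x/\varpi^\ZZ$. This gives it two orthogonal bases.

The first consists of the restrictions of the $\chi_\pi$, where $\pi$ runs over the regular representations modulo twisting by $\kappa$. Indeed, the value $\zeta$ of $\kappa$ on $D^\x_*$ is a primitive $a$-th root of unity, and
$$\chi_\pi\cdot1_{D^\x_*}=\frac1a\sum_{j=0}^{a-1}\zeta^{-j}\chi_{\pi\otimes\kappa^j}.$$
This is non-zero exactly when $\pi$ is regular. The second basis, given by the Peter--Weyl theorem, consists of the functions $\Tr\widetilde\Pi$, one for each $\sigma$-invariant $\Pi$.

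For admissible $f$ of positive degree with $f(0)\ne0$, define operators on $L^2(\mathfrak c,\nu)$ by
$$(T_f\phi)(\gamma)=\int\phi(u(0)\gamma)\,d\mu_f(u),\qquad(T'_f\phi)(\delta)=\int\phi(u'(0)\delta)\,d\mu'_f(u').$$
The first makes sense because $\Nrd u(0)=\Nm f(0)$ is a norm. It is diagonal in the first basis, with eigenvalues $\eta_f(\pi)$. The second is diagonal in the second basis, with eigenvalues $\eta'_f(\Pi)$.

The restrictions of $b(u\gamma)$ to $t=0$ and $t=\infty$ are the characteristic polynomials of $u(0)\gamma$ and $\gamma$. Those of $b(u'\delta)$ are the characteristic polynomials of $(u'(0)\delta)^a$ and $\delta^a$. Apply Theorem \ref{geometric} to the function $\phi(b|_0)\overline{\psi(b|_\infty)}$, with $\phi,\psi$ bounded. We get $(T_f\phi,\psi)=(T'_f\phi,\psi)$, that is,
$$T_f=T'_f.$$

If $f=\Nrd(t+x)$, then $\mu'_f$ is the invariant probability measure on the conjugacy class of $t+x$. Hence
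\begin{equation}\label{degreeone}
\eta'_f(\Pi)=\chi_\Pi(x)/\dim\Pi.
\end{equation}
These $x$ are dense, so the operators $T'_f$ separate the representations $\Pi$. Thus their joint eigenspaces are the lines spanned by the functions $\Tr\widetilde\Pi$. Each vector of the first basis is a joint eigenvector, so it lies on one of these lines. The two bases therefore agree up to scalars, and the eigenvalues agree. We absorb the scalars into the $\widetilde\Pi$. Uniqueness follows from the linear independence of characters. \qed

\subsection{Proof of Theorem \ref{gaudin}}
Let $f,f_1$ be admissible, with $\Nm(ff_1)$ separable. By Lemma \ref{product} and \eqref{deltamult}, multiplication of polynomials takes $\mu_f\x\mu_{f_1}$ to a multiple of $\mu_{ff_1}$. The factor is $1$, by comparing total masses. So $h_fh_{f_1}=h_{ff_1}$, and similarly for $h'$.

The operators $h_f$ and $h'_f$ depend continuously on $f$, since $\Nrd$ is a proper submersion over the separable polynomials. Any admissible $f_1$ is a limit of admissible polynomials whose norms are prime to $\Nm f$. The span $\mathcal H$ is finite-dimensional, hence closed, and it contains $(h_1,h'_1)=1$. This proves (i).

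For (ii), it is enough to show that
\begin{equation}\label{traces}
\Tr(h_f\tau,V)=\Tr(h'_f\tau',V')
\end{equation}
for all $f$. By Theorem \ref{shintani}(ii), the central character of $\Pi_j$ is that of $\pi_j$ composed with $\Nm$. So if $\varpi^a$ acts non-trivially on the tensor product of the $\pi_j$, then $V=V'=0$. Otherwise the left side of \eqref{traces} equals
$$\iint\chi_{\pi_\infty}(\gamma)\prod_{j=1}^r\chi_{\pi_j}(u(t_j)\gamma)\ d\mu_f(u)\,d\gamma,$$
and the right side equals
$$\iint\Tr\widetilde\Pi_\infty(\delta)\prod_{j=1}^r\Tr\widetilde\Pi_j(u'(t_j)\delta)\ d\mu'_f(u')\,d\delta.$$
By Theorem \ref{shintani}(ii), the two integrands are the same function of $b$. So \eqref{traces} follows from Theorem \ref{geometric}, or from Subsection \ref{classes} if $f=1$.

If $a$ is prime to $N$, then $D^\x_*$ contains an element of $F^\x$. So $\tau$ is a non-zero scalar. By (ii), $eV\ne0$ then implies $eV'\ne0$. Taking for $e$ the primitive idempotents of $\mathcal H$, we obtain (iii). \qed

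\subsection{Proof of Theorem \ref{shintani}(iv)}
This is a comparison of trace formulas for compact quotients, on the pattern of \cite[Chapter 1]{AC}. We use three known facts about $\GL(N)$:
\begin{enumerate}[label=(\alph*)]
\item At an unramified place, a spherical function and its image under the base change homomorphism have matching orbital integrals (\cite[Chapter 1, \S4]{AC}, \cite{HL}).
\item An automorphic representation of a division algebra has a Jacquet--Langlands transfer to $\GL(N)$. If this transfer is cuspidal, it is given at every place by the local correspondence (\cite{Ba,BR}).
\item If one cuspidal representation is the cyclic lifting of another at almost all places, then it is so at all places (\cite[Chapter 3]{AC}, \cite{HL}).
\end{enumerate}

As before, assume that $\pi$ is trivial on $\varpi^a$. Choose a cyclic extension $\kk'/\kk$ of global fields of degree $a$ whose completion at a place $v_0$ is $L/F$, and such that $\kk$ has no real places. Choose another place $v_1$ which is inert in $\kk'$, and a finite place $v_2$ which splits completely.

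Extend $D$ and $\DD$ to division algebras over $\kk$ which are split outside $v_0,v_1$. Then $\kk'$ embeds into $\DD$, which gives global versions of $D'$ and $\Sigma$. For $v\ne v_0,v_1$ we have $\Sigma_v^\x\simeq\GL(N,\kk'_v)\sigma$.

Let $K$ be $\kk$ or one of its completions. Let $q\in K[y]$ be monic and separable of degree $N$ with $q(0)\neq0$, and put $E=K[y]/(q)$. The bimodule argument of Proposition \ref{points} shows that $q$ is the characteristic polynomial of some $\delta^a$, with $\delta\in\Sigma^\x(K)$, if and only if $[y]=[\DD]$ in $\Br E$. In that case $E$ splits $D$, so $q$ also comes from an element $\gamma\in D^\x(K)$. Both elements are unique up to conjugacy, and both have centralizer $E^\x$. By the Hasse principle for $\Br E$, a polynomial over $\kk$ comes from $\Sigma$ if and only if it does so at every place.

We say that functions $\phi_v$ on $\Sigma_v^\x$ and $\psi_v$ on $D_v^\x$ {\em match} if their orbital integrals agree for each such $q$; the integral over a non-existent class is zero. Suppose that $\phi=\prod\phi_v$ and $\psi=\prod\psi_v$ match everywhere, and that at $v_1$ they are supported over separable polynomials. The geometric sides of the two trace formulas then agree term by term, up to one constant. So
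\begin{equation}\label{global}
\Tr\big(\phi,L^2(D'^\x\backslash D'^\x_{\mathbb A}/\varpi^\ZZ)\big)=\text{const}\cdot\Tr\big(\psi,L^2(D^\x\backslash D^\x_{\mathbb A}/\varpi^{a\ZZ})\big).
\end{equation}
Here $\varpi$ is placed at $v_0$, and both quotients are compact.

By weak approximation, choose $\delta_0\in\Sigma^\x(\kk)$ with separable characteristic polynomial such that $\Tr\widetilde\Pi(\delta_0)\ne0$ at $v_0$. We also require that at $v_2$ the element $\delta_0^a$ be elliptic, and that the character of some supercuspidal representation not vanish on it. Let $S$ be a finite set of places, containing $v_0,v_1,v_2$ and the archimedean places, outside which all the data are unramified and $\delta_0$ is integral. We choose matching functions as follows.

\begin{itemize}
\item At $v_0$ take $\psi_{v_0}=\overline{\chi_\pi}\cdot1_{D^\x_*}$, and let $\phi_{v_0}$ be a suitable multiple of $\overline{\Tr\widetilde\Pi}$. They match by parts (i) and (ii) of the theorem.
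\item At $v_2$ let $\psi_{v_2}$ be a supercuspidal matrix coefficient restricted to a fiber of $|\det|$, with non-zero orbital integral at $\delta_0^a$. Let $\phi_{v_2}$ be its tensor product with $a-1$ idempotents of small compact open subgroups.
\item At the other places of $S$ take any matching pair with non-zero orbital integral at $\delta_0$, supported at $v_1$ very close to the class of $\delta_0$. At finite places such pairs exist because the characteristic polynomial is a submersion over the separable locus. At the complex places, which split, we use convolution.
\item Outside $S$ take spherical functions as in (a).
\end{itemize}

Suppose that the spherical functions are units. Then finitely many classes contribute to \eqref{global}, and by shrinking the support at $v_1$ we keep only the class of $\delta_0$. So the traces are non-zero.

Now vary the spherical functions, and use the linear independence of characters of the spherical Hecke algebra. We get automorphic representations $\boldsymbol\pi$ and $\boldsymbol\Pi$ on which our functions at $S$ act non-trivially, and such that $\boldsymbol\Pi$ is the lifting of $\boldsymbol\pi$ outside $S$. By the choice at $v_0$ we have $\boldsymbol\Pi_{v_0}\simeq\Pi$ and $\boldsymbol\pi_{v_0}\simeq\pi\otimes\kappa^j$ for some $j$. By the choice at $v_2$, both transfers to $\GL(N)$ are cuspidal. Now (b) and (c) give $\Pi=\Lift(\pi\otimes\kappa^j)=\Lift(\pi)$. \qed

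\subsection{Proof of Theorem \ref{main}}
Part (i) follows from Theorem \ref{shintani}(iii) and (iv). Part (ii) follows from (i) and \eqref{degreeone}. \qed

\subsection{The twist is necessary}\label{counter}
Let $F=\mathbb Q_p$ and $N=a=2$. Let $E/F$ be a biquadratic extension with quadratic subfields $L_1,L_2,L_3$. Take a unitary $\pi$ whose parameter is induced from a character $\theta$ of $L_3^\x$, such that the ratio of $\theta$ and its Galois conjugate has large conductor. Then $\pi$ is regular for both $L_1$ and $L_2$. Let $\Pi_1,\Pi_2$ be its liftings.

The untwisted probability measure attached to a generator $x$ of $E$ depends only on the minimal polynomial of $x$ over $F$. If \eqref{formula} held for this measure over both $L_1$ and $L_2$, the normalized characters of $\Pi_1$ and $\Pi_2$ would agree on $E^\x$. The first has absolute value $1$ on $L_1^\x$, so $L_1^\x$ would act by scalars in $\Pi_2$.

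The commutators with $L_1^\x$ generate a non-central normal subgroup of the norm one group of the quaternion algebra over $L_2$, and the closure of this subgroup is open. So only finitely many $\Pi_2$, up to twists by characters, would be possible. This is false, since the conductor of the adjoint parameter of $\Pi_2$ is unbounded as $\theta$ varies.

\end{document}
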